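\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{claim}[theorem]{Claim}
\newtheorem*{corollary*}{Corollary}
\newcommand{\repname}{}
\newtheorem*{repinner}{\repname}
\newenvironment{reptheorem}[2]{\renewcommand{\repname}{Theorem \ref{#1}}\begin{repinner}[#2]}{\end{repinner}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{convention}{Convention}
\newenvironment{subproof}{\begin{proof}\renewcommand{\qedsymbol}{$\triangleleft$}}{\end{proof}}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\Av}{\mathcal M}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
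\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\re}{Re}

\begin{document}

\title[Ellipsoids in dimension four]{Ellipsoids in dimension four: lattice points and the central limit theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the number of integer points in an arbitrary four-dimensional ellipsoid, dilated by a factor $r$, differs from its volume by $O(r^2\log^2r)$, uniformly in the center. We also show that in $\R^4$ the central limit theorem for centered ellipsoids holds at the rate $O(N^{-1}\log^2N)$ whenever the summands have a finite fourth moment; Esseen ('45) obtained $O(N^{-4/5})$. Both exponents are best possible, and in neither estimate can the logarithmic factor be replaced by a constant. The corresponding results in dimensions five and higher are due to G\"otze ('04) and G\"otze--Zaitsev ('14). Both theorems are reduced to a sharp estimate, at the critical exponent, for the moments of a height function along expanding horocycles in the space of lattices.
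\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and motivation}

Given a positive definite quadratic form $Q$ on $\R^d$, one can ask how closely the number of integer points in the ellipsoid $\{Q\le r^2\}$ follows its volume. One can also ask how closely the probability that a normalized sum of $N$ independent random vectors lies in $\{Q\le x\}$ follows its Gaussian limit. Since the work of Esseen \cite{Esseen} the two questions have been studied together, with $N$ in the role of $r^2$. In both of them the relative error cannot in general be smaller than $r^{-2}=N^{-1}$, because an integral form takes only integer values.

For $d\ge5$ this order is known to be attained, for every form. For $d=4$ it is not attained even by the sphere, although there the loss is only logarithmic. The purpose of this paper is to show that the loss is at most logarithmic for \emph{every} four-dimensional ellipsoid, and for \emph{every} distribution with four moments. No arithmetic assumption is made on either.

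\begin{convention}
We write $A\lesssim B$ if $A\le CB$ for some constant $C$, and $A\asymp B$ if $A\lesssim B\lesssim A$. Constants may always depend on $d$. Any further dependence is specified in the statement being proved. The letter $c$ denotes small positive constants with the same dependence.
\end{convention}

\begin{convention}
We let $e(x)=e^{2\pi ix}$. A quadratic form is written as $Q(x)=x\cdot Ax$ with $A$ symmetric, and we let $Q^*(x)=x\cdot A^{-1}x$.
\end{convention}

\begin{convention}
A proof which sits inside another proof is closed by the symbol $\triangleleft$.
\end{convention}

\smallskip
\noindent\textbf{Glossary of Notation.}
\begin{itemize}
\item $E_Q(r,a)$ \dotfill the lattice point remainder (\S\ref{subsectionlattice})
\item $D_N$ \dotfill the error in the central limit theorem (\S\ref{subsectionclt})
\item $a_r$, $u_t$, $K$ \dotfill diagonal and unipotent matrices, and $\SO(2)$ (Section \ref{sectionprelim})
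\item $\alpha_k$, $\alpha$ \dotfill height functions on the space of lattices (Section \ref{sectionprelim})
\item $\|v\|_\rho$ \dotfill the size of a multivector at scale $\rho$ (Section \ref{sectionprelim})
\item $\Lambda_B$, $H_B(r,t)$ \dotfill the lattice attached to $B$, and the height along its orbit (Section \ref{sectioncorr})
\end{itemize}

\subsection{The lattice point problem}\label{subsectionlattice}
For $r>0$ and $a\in\R^d$ let
\[
E_Q(r,a):=\#\{x\in\Z^d:Q(x-a)\le r^2\}-\vol\{x\in\R^d:Q(x)\le r^2\}.
\]
Landau \cite{Landau} proved that $E_Q=O(r^{d-2+2/(d+1)})$. For diagonal forms, Jarn\'ik \cite{Jarnik} improved this to $O(r^{d-2})$ when $d\ge5$ and to $O(r^2\log^2r)$ when $d=4$. The bound $O(r^{d-2})$ was extended to arbitrary forms by Bentkus and G\"otze \cite{BG1} for $d\ge9$, and by G\"otze \cite{Gotze} for $d\ge5$. A dynamical treatment, which also covers indefinite forms, was given by Buterus, G\"otze, Hille, and Margulis \cite{BGHM}.

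When $d=4$, Landau's exponent is $12/5$. The best exponent for an arbitrary centered ellipsoid that we know of in print is $2+9/26$, a case of Guo's theorem on smooth convex bodies \cite{Guo}; see however Remark \ref{remarkepsilon}. For the centered sphere one has Walfisz's bound $O(r^2\log^{2/3}r)$; see the survey \cite{IKKN}.

\subsection{The central limit theorem}\label{subsectionclt}
Let $X,X_1,X_2,\ldots$ be independent identically distributed vectors in $\R^d$. We will always assume that
\begin{equation}\label{standing}
\E X=0,\qquad \E|X|^4<\infty,\qquad\text{and the covariance of $X$ is nonsingular.}
\end{equation}
Let $Z_N=X_1+\dots+X_N$ and $S_N=Z_N/\sqrt N$. Let $Y$ be the centered Gaussian vector with the same covariance as $X$, and let
\[
D_N:=\sup_{x\ge0}\big|\P(Q(S_N)\le x)-\P(Q(Y)\le x)\big|.
\]
Esseen \cite{Esseen} obtained the rate $N^{-d/(d+1)}$, which for $d=4$ is $N^{-4/5}$. The optimal rate $N^{-1}$ was proved by Bentkus and G\"otze \cite{BG2} for $d\ge9$, and by G\"otze and Zaitsev \cite{GZ} for $d\ge5$.

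If the ellipsoid is not centered, the Gaussian law has to be corrected. Let $p$ be the density of $Y$. We denote by $\Psi_N$ the signed measure with density
\[
p-\frac1{6\sqrt N}\,\E\big[(X\cdot\nabla)^3p\big].
\]
The correction term is odd, so it does not change the measure of a centered ellipsoid.

\section{Main results}

\begin{convention}
Each theorem in this section carries the number under which it is proved below.
\end{convention}

Our first result extends Jarn\'ik's four-dimensional estimate from diagonal forms to all forms.

\begin{reptheorem}{theoremlattice}{Lattice points}
Let $Q$ be a positive definite quadratic form on $\R^4$. Then for all $r\ge2$ and $a\in\R^4$:
\begin{itemize}
\item[(i)] $|E_Q(r,a)|\lesssim r^2\log^2r$;
\item[(ii)] $\#\{x\in\Z^4:r^2\le Q(x-a)\le r^2+1\}\lesssim r^2\log r$.
\end{itemize}
The constants depend only on upper and lower bounds for the eigenvalues of $Q$.
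\end{reptheorem}

In particular, on every flat four-dimensional torus, Weyl's law for the number of eigenvalues up to $\lambda$ holds with remainder $O(\lambda\log^2\lambda)$. The probabilistic counterpart is as follows.

\begin{reptheorem}{theoremclt}{Central limit theorem}
Let $X$ be a random vector in $\R^4$ satisfying \eqref{standing}, let $Q$ be positive definite, and let $a\in\R^4$. Then for $N\ge2$,
\[
\sup_{x\ge0}\big|\P\big(Q(S_N-a)\le x\big)-\Psi_N\{y:Q(y-a)\le x\}\big|\lesssim\frac{\log^2N}N,
\]
with a constant depending on $Q$, $a$, and the law of $X$. In particular, $D_N\lesssim N^{-1}\log^2N$.
\end{reptheorem}

Pearson's statistic for a multinomial sample with five cells has the form $Q(S_N)$ with $d=4$, so we obtain:

\begin{corollary*}
Fix five positive cell probabilities. The distribution function of Pearson's statistic for a sample of size $N$ is uniformly within $O(N^{-1}\log^2N)$ of that of the $\chi^2$ law with four degrees of freedom.
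\end{corollary*}

Both theorems rest on an estimate for the action of $\SL_2(\R)$ on unimodular lattices in $\R^d\times\R^d$. The notation is explained in Section \ref{sectionprelim}. The function $\alpha(\Lambda)$ is comparable to the number of points of $\Lambda$ in the unit ball.

\begin{reptheorem}{theoremmoment}{The critical moment}
Fix $d\ge2$ and $M\ge1$. For every unimodular lattice $\Lambda\subset\R^{2d}$ with $\alpha(\Lambda)\le M$ and every $r\ge1$,
\[
\int_0^1\alpha(a_ru_t\Lambda)^{2/d}\,dt\lesssim1+\log r,
\]
with a constant depending only on $d$ and $M$.
\end{reptheorem}

\begin{remark}\label{remarkepsilon}
The closest earlier result is the averaging estimate of \cite{BGHM}, which bounds the moment of order $\beta>2/d$ by $O_\beta(r^{\beta d-2})$. Our applications require the moment of order $1/2$, which lies in that range exactly when $d\ge5$. If one lets $\beta$ decrease to $2/d$, their estimate gives $r^\epsilon$ in place of $\log r$ in Theorem \ref{theoremmoment}. Inserted into Sections \ref{sectionlattice} and \ref{sectionclt}, this would give $O(r^{2+\epsilon})$ and $O(N^{-1+\epsilon})$. The endpoint needs a different argument, which must allow for the vectors fixed by $\SL_2(\R)$ in the exterior powers of $\R^{2d}$. We combine an exact supermartingale in the middle exterior power with the function introduced by Benoist and Quint \cite{BQ} to handle fixed vectors.
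\end{remark}

\begin{remark}
Theorem \ref{theoremmoment} is sharp, and so are the powers of $r$ and $N$ in Theorems \ref{theoremlattice} and \ref{theoremclt}; see Section \ref{sectionsharp}. We do not determine the exact logarithmic factors in the latter two theorems. The examples only show that $\log\log r$ and $\log\log N$ are necessary. The exact order of the remainder is unknown even for the sphere.
\end{remark}

\noindent\textbf{The structure of the paper.}
Section \ref{sectionprelim} collects what we need about lattices and representations of $\SL_2(\R)$. In Section \ref{sectioncorr} we bound theta series and characteristic functions by the height of a point on a horocycle. In Sections \ref{sectionlattice} and \ref{sectionclt} we deduce Theorems \ref{theoremlattice} and \ref{theoremclt} from Theorem \ref{theoremmoment}, which is then proved in Section \ref{sectionmoment}. Section \ref{sectionsharp} contains the lower bounds.

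\section{Preliminaries on lattices and representations}\label{sectionprelim}

Fix $d\ge2$. The group $G=\SL_2(\R)$ acts on $\R^{2d}=\R^d\times\R^d=\R^2\otimes\R^d$ through the first factor. Let
\[
a_r=\begin{bmatrix}r&0\\0&r^{-1}\end{bmatrix},\qquad u_t=\begin{bmatrix}1&t\\0&1\end{bmatrix},
\]
so that $a_ru_t(x,y)=(r(x+ty),y/r)$. The group $K=\SO(2)$ acts by isometries, and we integrate over it with respect to the Haar probability measure $d\kappa$. We let $\|g\|$ be the operator norm of $g\in G$ on $\R^2$. Thus $\|g^{-1}\|=\|g\|$ and $g\in Ka_{\|g\|}K$.

\subsection{Height functions}
All lattices in $\R^{2d}$ will be unimodular. A subgroup $\Delta$ of a lattice $\Lambda$ is \emph{primitive} if it is the intersection of $\Lambda$ with a linear subspace. If $\Delta$ has rank $k$, let $v_\Delta\in\bigwedge^k\R^{2d}$ be the wedge product of a basis of $\Delta$. It is defined up to sign, and its Euclidean norm $|v_\Delta|$ is the covolume of $\Delta$. This norm equals $1$ if $k=0$ or $k=2d$.

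\begin{definition}
For $0\le k\le 2d$, let $\alpha_k(\Lambda)$ be the maximum of $|v_\Delta|^{-1}$ over primitive subgroups $\Delta\subset\Lambda$ of rank $k$. Let $\alpha=\max_k\alpha_k$.
\end{definition}

Write $k^*=\min(k,2d-k)$. The eigenvalues of $a_r$ on $\bigwedge^k\R^{2d}$ are of the form $r^j$ with $|j|\le k^*$. Hence
\begin{equation}\label{lipschitz}
\alpha(g\Lambda)\le\|g\|^d\alpha(\Lambda).
\end{equation}

We use two standard facts. First, let $\Delta,\Delta'$ be primitive, and let $\Delta\vee\Delta'$ be the smallest primitive subgroup containing both. Then \cite[Lemma 5.6]{EMM}
\begin{equation}\label{submodular}
|v_{\Delta\cap\Delta'}|\,|v_{\Delta\vee\Delta'}|\le|v_\Delta|\,|v_{\Delta'}|.
\end{equation}
If $\Delta\ne\Delta'$ both have rank $k$, then the groups on the left have ranks $k-j$ and $k+j$ for some $j\ge1$.

Second, let $\lambda_1\le\dots\le\lambda_{2d}$ be the successive minima of $\Lambda$. By Minkowski's theory \cite{Cassels}, we have $\alpha_k(\Lambda)\asymp(\lambda_1\cdots\lambda_k)^{-1}$, and the ball of radius $\rho$ about the origin contains $\lesssim\prod_i(1+\rho/\lambda_i)$ points of $\Lambda$. Consequently, for each fixed $c>0$,
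\begin{equation}\label{gaussian}
\sum_{w\in\Lambda}e^{-c|w|^2}\lesssim\alpha(\Lambda).
\end{equation}

\subsection{Binary forms}
Let $m\ge1$. Every nonzero $w\in\Sym^m\R^2$ factors as $\ell_1\cdots\ell_m$ with $\ell_i\in\C^2$. We let
\[
[w]:=|\ell_1|\cdots|\ell_m|,\qquad[0]:=0,
\]
using the Hermitian norm on $\C^2$. This does not depend on the factorization. For $m=0$ we let $[w]=|w|$. The function $[\,\cdot\,]$ is $K$-invariant, it is comparable to any norm by compactness, and it satisfies
\begin{equation}\label{bracket}
\|g\|^{-m}[w]\le[gw]\le\|g\|^m[w].
\end{equation}

For $0<\theta\le2$ and $\omega>1$ let
\[
c_\theta(\omega):=\frac1{2\pi}\int_0^{2\pi}\big(\omega^2\cos^2\psi+\omega^{-2}\sin^2\psi\big)^{-\theta/2}\,d\psi.
\]
This equals $\int_K|a_\omega\kappa x|^{-\theta}d\kappa$ for every unit vector $x\in\R^2$. Direct integration gives $c_2(\omega)=1$, so $c_\theta(\omega)\le1$ by H\"older's inequality. If $\theta<2$, the integrands are therefore bounded in $L^{2/\theta}$, and they tend to zero almost everywhere as $\omega\to\infty$. Thus
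\begin{equation}\label{decay}
\lim_{\omega\to\infty}c_\theta(\omega)=0\qquad(0<\theta<2).
\end{equation}

\begin{lemma}\label{lemmamean}
If $m\ge1$, $0\ne w\in\Sym^m\R^2$, and $0<\theta\le2$, then
\[
\int_K\left(\frac{[a_\omega\kappa w]}{[w]}\right)^{-\theta/m}d\kappa\le c_\theta(\omega).
\]
\end{lemma}
\begin{proof}
By H\"older's inequality applied to the $m$ factors, it is enough to show that $\int_K|a_\omega\kappa\ell|^{-\theta}d\kappa\le c_\theta(\omega)$ for every unit vector $\ell\in\C^2$. Write $\ell=\sqrt s\,x+i\sqrt{1-s}\,y$, where $x,y\in\R^2$ are unit vectors and $0\le s\le1$. Then
\[
|a_\omega\kappa\ell|^2=s|a_\omega\kappa x|^2+(1-s)|a_\omega\kappa y|^2,
\]
and the claim follows from the convexity of $u\mapsto u^{-\theta/2}$.
\end{proof}

\subsection{The size of a multivector at a given scale}
For each $k$, fix an isomorphism of $G$-modules
\[
\textstyle\bigwedge^k\R^{2d}\cong\bigoplus_j\Sym^{m_j}\R^2,\qquad v\mapsto(v_j)_j.
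\]
Here $0\le m_j\le k^*$. For $k=0$ and $k=2d$ we take an isometry onto $\R$.

\begin{definition}
For $\rho>0$ and $v\in\bigwedge^k\R^{2d}$, let $\|v\|_\rho:=\max_j\rho^{m_j}[v_j]$.
\end{definition}

This quantity is $K$-invariant in $v$, and it is continuous and nondecreasing in $\rho$. Moreover,
\begin{equation}\label{scales}
\|v\|_1\asymp|v|,\qquad\|v\|_{s\rho}\le s^{k^*}\|v\|_\rho\ \ (s\ge1),\qquad\|v\|_{\rho/\|g\|}\le\|gv\|_\rho\le\|v\|_{\rho\|g\|}.
\end{equation}
The next lemma is a form of the ``mother inequality'' of \cite{BQ}. For $\SL_2(\R)$ it has a short proof.

\begin{lemma}\label{lemmamother}
There exists $C_0=C_0(d)$ such that for all $\rho\ge1$ and all primitive subgroups $\Delta,\Delta'$ of a lattice,
\[
\|v_{\Delta\cap\Delta'}\|_\rho\,\|v_{\Delta\vee\Delta'}\|_\rho\le C_0^2\,\|v_\Delta\|_\rho\,\|v_{\Delta'}\|_\rho.
\]
\end{lemma}
\begin{proof}
For each of the two multivectors on the left, choose a component at which the maximum defining $\|\cdot\|_\rho$ is attained. Together these components have at most $2d$ linear factors. For a given $\ell\in\C^2\setminus\{0\}$, the set of $\kappa$ for which the first coordinate of $\kappa\ell$ has modulus less than $\eta|\ell|$ has measure $O(\eta)$. So there exists $\kappa$ such that $g=a_\rho\kappa$ satisfies $|g\ell|\gtrsim\rho|\ell|$ for all of these factors. By \eqref{submodular} applied in $g\Lambda$, and by \eqref{scales},
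\[
\|v_{\Delta\cap\Delta'}\|_\rho\|v_{\Delta\vee\Delta'}\|_\rho\lesssim|gv_{\Delta\cap\Delta'}|\,|gv_{\Delta\vee\Delta'}|\le|gv_\Delta|\,|gv_{\Delta'}|\lesssim\|v_\Delta\|_\rho\|v_{\Delta'}\|_\rho.\qedhere
\]
\end{proof}

\section{The correspondence principle}\label{sectioncorr}

For $B\in\GL_d(\R)$, $r\ge1$, and $t\in\R$, let
\[
\Lambda_B:=|\det B|^{-1/(2d)}\,(\Z^d\times B\Z^d),\qquad H_B(r,t):=\alpha(a_ru_t\Lambda_B).
\]
The function $H_B$ is even in $t$, since $\Lambda_B$ is preserved by $(x,y)\mapsto(-x,y)$. By \eqref{gaussian},
\begin{equation}\label{bilinear}
\sum_{m,n\in\Z^d}\exp\big(-cr^{-2}|m|^2-cr^2|n+tBm|^2\big)\lesssim H_B(r,t),
\end{equation}
uniformly for $B$ in a compact subset of $\GL_d(\R)$.

We now show that the Fourier transforms arising in our two problems are both controlled by $H_B^{1/2}$. The first statement is Weyl differencing, in the form used in \cite{Gotze,BGHM}. For $\re z>0$ let
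\[
\Theta(z):=\sum_{x\in\Z^d-a}e^{-2\pi zQ(x)}.
\]

\begin{lemma}[Correspondence principle, form 1]\label{lemmatheta}
For $r\ge1$, $t\in\R$, and $a\in\R^d$,
\[
|\Theta(r^{-2}+it)|\lesssim r^{d/2}H_{2A}(r,t)^{1/2}.
\]
The constant depends only on upper and lower bounds for the eigenvalues of $Q$.
\end{lemma}
\begin{proof}
Expand $|\Theta|^2$ as a sum over pairs $(x,y)$, and put $m=x-y$ and $w=(x+y)/2$. Then $Q(x)+Q(y)=2Q(w)+Q(m)/2$ and $Q(x)-Q(y)=2w\cdot Am$. For fixed $m\in\Z^d$, the vector $w$ runs over a translate of $\Z^d$. Poisson summation in $w$ gives
\[
|\Theta(r^{-2}+it)|^2\lesssim r^d\sum_{m,n\in\Z^d}\exp\Big(-\pi r^{-2}Q(m)-\frac\pi4r^2Q^*(n+2tAm)\Big).
\]
Now apply \eqref{bilinear}.
\end{proof}

The second statement uses the reduction to random signs developed in \cite{BG2,GZ}. The matrices $B$ which appear in it need not be symmetric.

\begin{lemma}[Correspondence principle, form 2]\label{lemmachar}
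Let $X$ satisfy \eqref{standing}. There is a compact set $\mathcal B\subset\GL_d(\R)$ with the following property. For every large $N$ there exists a probability measure $\pi_N$ on $\mathcal B$ such that for all $t\in\R$ and $\xi\in\R^d$,
\[
\big|\E\,e\big(tQ(Z_N)+\xi\cdot Z_N\big)\big|\lesssim e^{-cN}+N^{-d/4}\int H_B(\sqrt N,t)^{1/2}\,d\pi_N(B).
\]
The set $\mathcal B$ and the constants depend only on $Q$ and the law of $X$.
\end{lemma}
\begin{proof}
Let $X_j',X_j''$ be independent copies of $X$, and let $\varepsilon_j$ be independent random signs. We may assume that
\[
X_j=\tfrac12(X_j'+X_j'')+\varepsilon_jT_j,\qquad T_j:=\tfrac12(X_j'-X_j'').
\]
The support of $T_1$ spans $\R^d$. So there are disjoint closed balls $O_1,\dots,O_d$, each having probability at least $p_0>0$ under the law of $T_1$, such that every matrix whose $i$th column lies in $O_i$ for all $i$ is invertible. Let $\mathcal O$ be the compact set of these matrices, and let
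\[
\mathcal B=\{4L^{\mathsf T}AJ:J,L\in\mathcal O\}.
\]

Let $m$ be the largest even integer not exceeding $p_0N/4$. By Chernoff's bound, outside an event of probability $O(e^{-cN})$ each ball contains $T_j$ for at least $2m$ indices $j\le N$. In that case, take the first $2m$ such indices for each ball, and arrange the corresponding vectors as the columns of matrices $J_1,\dots,J_m,L_1,\dots,L_m\in\mathcal O$. Now condition on everything except the signs with these indices. Then $Z_N$ is a constant plus $U+V$, where
\[
U=\sum_{j=1}^mJ_j\sigma_j,\qquad V=\sum_{k=1}^mL_k\sigma_k',
\]
and the $\sigma_j,\sigma_k'$ are independent and uniform in $\{\pm1\}^d$. Let $I$ denote the conditional expectation of $e(tQ(Z_N)+\xi\cdot Z_N)$.

The phase is the sum of a function of $U$, a function of $V$, and $2tU\cdot AV$. Let $\gamma(y)=\prod_{i=1}^d\cos(2\pi y_i)$, and let $\widetilde V$ be the difference of two independent copies of $V$. The Cauchy--Schwarz inequality in $U$, followed by H\"older's inequality, gives
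\[
|I|^2\le\E\prod_{j=1}^m\big|\gamma(2tJ_j^{\mathsf T}A\widetilde V)\big|\le\prod_{j=1}^m\Big(\E\,\gamma(2tJ_j^{\mathsf T}A\widetilde V)^m\Big)^{1/m}.
\]
We have $\gamma(y)^m=\E\,e(W\cdot y)$, where $W$ is a sum of $m$ new independent sign vectors. Averaging over $\widetilde V$ first and using H\"older's inequality again, we get
\[
\E\,\gamma(2tJ_j^{\mathsf T}A\widetilde V)^m=\E\prod_{k=1}^m\gamma(tB_{jk}W/2)^2\le\prod_{k=1}^m\Big(\E\,\gamma(tB_{jk}W/2)^{2m}\Big)^{1/m},
\]
where $B_{jk}=4L_k^{\mathsf T}AJ_j\in\mathcal B$.

Now $|\gamma(y/2)|\le\exp(-\operatorname{dist}(y,\Z^d)^2)$, and $\P(W=w)\lesssim m^{-d/2}e^{-c|w|^2/m}$ by Stirling's formula. Since $m\asymp N$, the bound \eqref{bilinear} shows that
\[
\E\,\gamma(tB_{jk}W/2)^{2m}\lesssim N^{-d/2}H_{B_{jk}}(\sqrt N,t).
\]
By the inequality of arithmetic and geometric means,
\[
|I|\lesssim N^{-d/4}\,\frac1{m^2}\sum_{j,k}H_{B_{jk}}(\sqrt N,t)^{1/2}.
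\]
The matrices $B_{jk}$ do not depend on $t$ or $\xi$, so taking expectations completes the proof.
\end{proof}

\section{Counting lattice points, modulo a moment estimate}\label{sectionlattice}

In this section and the next we let $d=4$, and we assume Theorem \ref{theoremmoment}.

\begin{theorem}\label{theoremlattice}
Let $Q$ be a positive definite quadratic form on $\R^4$. Then for all $r\ge2$ and $a\in\R^4$:
\begin{itemize}
\item[(i)] $|E_Q(r,a)|\lesssim r^2\log^2r$;
\item[(ii)] $\#\{x\in\Z^4:r^2\le Q(x-a)\le r^2+1\}\lesssim r^2\log r$.
\end{itemize}
The constants depend only on upper and lower bounds for the eigenvalues of $Q$.
\end{theorem}

We begin by putting Theorem \ref{theoremmoment} in the form in which it will be used.

\begin{proposition}\label{propositionH}
Let $r\ge2$. Uniformly for $B$ in a compact subset of $\GL_4(\R)$:
\begin{itemize}
\item[(i)] $\displaystyle\int_{-1}^1H_B(r,t)^{1/2}\,dt\lesssim\log r$;
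\item[(ii)] $\displaystyle\int_{1/r\le|t|\le1}H_B(r,t)^{1/2}\,\frac{dt}{|t|}\lesssim\log^2r$;
\item[(iii)] $H_B(r,t)^{1/2}\lesssim(rt)^{-2}$ whenever $r^{-2}\le|t|\le r^{-1}$.
\end{itemize}
\end{proposition}
\begin{proof}
We may restrict to $t>0$. Part (i) is Theorem \ref{theoremmoment}.

Let $\Lambda'$ be the image of $\Lambda_B$ under $(x,y)\mapsto(y,x)$. It is a product of two lattices in $\R^4$ whose nonzero vectors have length $\gtrsim1$. A nonzero vector of $u_s\Lambda'$ either has a nonzero second component, or has a nonzero first component lying in the first of these lattices. So its length is $\gtrsim1$, and therefore
\begin{equation}\label{bounded}
\alpha(u_s\Lambda')\lesssim1\quad\text{for all }s\in\R.
\end{equation}
Next, if $a_{rt}u_{1/t}(y,x)=(x',y')$, then $a_ru_t(x,y)=(x',\,x'/(r^2t)-y')$. By \eqref{lipschitz} it follows that
\begin{equation}\label{inversion}
H_B(r,t)\asymp\alpha(a_{rt}u_{1/t}\Lambda')\qquad(t\ge r^{-2}).
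\end{equation}
Part (iii) follows from \eqref{inversion}, \eqref{bounded}, and \eqref{lipschitz}.

For (ii), substitute $s=1/t$ and cut the range of $s$ into unit intervals. By \eqref{inversion} and \eqref{lipschitz}, the integral is
\[
\lesssim\sum_{1\le j\le r}\frac1j\int_0^1\alpha\big(a_{r/j}u_s(u_j\Lambda')\big)^{1/2}\,ds.
\]
By \eqref{bounded} and Theorem \ref{theoremmoment}, each of these integrals is $\lesssim\log r$.
\end{proof}

We also need a variant of Esseen's smoothing inequality. For a measure $\mu$ on $[0,\infty)$, write $\widehat\mu(z)=\int e^{-2\pi zs}\,d\mu(s)$.

\begin{lemma}\label{lemmasmoothing}
Let $R\ge1$ and $z_t=R^{-1}+it$. Let $\mu$ be a positive measure on $[0,\infty)$, and let $\nu$ be a signed measure on $[0,\infty)$ with density $\nu'$. Suppose that $e^{-2\pi s/R}$ is integrable with respect to $\mu$ and $|\nu|$. Then for $0\le x\le R$,
\[
\big|\mu[0,x]-\nu[0,x]\big|\lesssim\sup_{s\ge0}e^{-2\pi s/R}|\nu'(s)|+\int_{-1}^1\big|\widehat\mu(z_t)-\widehat\nu(z_t)\big|\,\frac{dt}{|z_t|}.
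\]
Moreover, $\mu[R,R+1]\lesssim\int_{-1}^1|\widehat\mu(z_t)|\,dt$. The constants are absolute.
\end{lemma}
\begin{proof}
Let $k_0(s)=(\sin\pi s/\pi s)^2$, let $k_1(s)=k_0(s)+k_0(s+1/2)$, and let $k_2$ be the multiple of $k_0(s/2)^2$ with integral $1$. The Fourier transforms of $k_1$ and $k_2$ are supported in $[-1,1]$, and
\[
\int_{|u|\ge|s|}k_2(u)\,du\lesssim(1+s^2)^{-1}\lesssim k_1(s).
\]

Let $g(s)=e^{2\pi s/R}\mathbf 1_{(-\infty,x]}(s)$. Its variation measure $|dg|$ has mass at most $2e^{2\pi}$, and its Fourier transform at $t$ is $\lesssim|z_t|^{-1}$. We can bound $|g(s)-g(s-u)|$ by the $|dg|$-measure of the closed interval with endpoints $s$ and $s-u$. This shows that $|g-g*k_2|\le C\,|dg|*k_1$ everywhere, with $C$ absolute. So the functions
\[
g_\pm=g*k_2\pm C\,|dg|*k_1
\]
satisfy $g_-\le g\le g_+$ and $\|g_\pm-g\|_{L^1}\lesssim1$. They are continuous and integrable, and their Fourier transforms are supported in $[-1,1]$ and are $\lesssim|z_t|^{-1}$ there.

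Since $\mu$ is positive, $\mu[0,x]$ lies between the two integrals $\int g_\pm(s)e^{-2\pi s/R}d\mu(s)$. By Fourier inversion, replacing $\mu$ with $\nu$ in these integrals produces an error bounded by the second term in the lemma. Replacing $g_\pm$ with $g$ then produces an error bounded by the first term.

The last assertion follows by applying Fourier inversion to $\int k_1(s-R)e^{-2\pi s/R}d\mu(s)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theoremlattice}]
Let $R=r^2$. Let $\mu$ be the image under $Q$ of counting measure on $\Z^4-a$, and let $\nu$ be the image of Lebesgue measure. Then
\[
\widehat\mu=\Theta,\qquad\nu'(s)=\frac{\pi^2s}{\sqrt{\det A}},\qquad\widehat\nu(z)=\frac1{4z^2\sqrt{\det A}}.
\]
Part (ii) follows from Lemma \ref{lemmasmoothing}, Lemma \ref{lemmatheta}, and Proposition \ref{propositionH}(i).

For (i), we apply Lemma \ref{lemmasmoothing} with $x=R$. The first term is $\lesssim R$. Suppose that $|t|\le1/r$. Then $y:=\re(1/z_t)=(R|z_t|^2)^{-1}\ge1/2$, so by Poisson summation
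\[
|\Theta(z_t)-\widehat\nu(z_t)|\lesssim|z_t|^{-2}\sum_{n\ne0}e^{-\pi yQ^*(n)/2}\lesssim|z_t|^{-2}y^{-2}=R^2|z_t|^2.
\]
Thus this range contributes $\lesssim R^2\int_{|t|\le1/r}|z_t|\,dt\lesssim R$. In the range $1/r\le|t|\le1$, the function $\widehat\nu$ contributes $\lesssim R$, while $\Theta$ contributes $\lesssim R\log^2r$ by Lemma \ref{lemmatheta} and Proposition \ref{propositionH}(ii).
\end{proof}

\section{The rate in the central limit theorem}\label{sectionclt}

\begin{theorem}\label{theoremclt}
Let $X$ be a random vector in $\R^4$ satisfying \eqref{standing}, let $Q$ be positive definite, and let $a\in\R^4$. Then for $N\ge2$ and $x\ge0$,
\begin{equation}\label{clt}
\big|\P\big(Q(S_N-a)\le x\big)-\Psi_N\{y:Q(y-a)\le x\}\big|\lesssim\frac{\log^2N}N,
\end{equation}
with a constant depending on $Q$, $a$, and the law of $X$.
\end{theorem}

\begin{proof}
We may assume that $N$ is large. After a linear change of variables, we may also assume that the covariance of $X$ is the identity. Choose $C_1\ge1$ so that
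\[
|\Psi_N|\{y:Q(y-a)>C_1\log N\}\lesssim N^{-1}.
\]
It is enough to prove \eqref{clt} for $x\le C_1\log N$. Indeed, since $\Psi_N$ has total mass $1$, the case $x=C_1\log N$ gives $\P(Q(S_N-a)>C_1\log N)\lesssim N^{-1}\log^2N$, and this implies \eqref{clt} for all larger $x$.

Let $\mu$ and $\nu$ be the images of the law of $S_N$ and of $\Psi_N$ under the map $y\mapsto NQ(y-a)$. We apply Lemma \ref{lemmasmoothing} with $R=C_1N\log N$. Polar coordinates show that $|\nu'|\lesssim N^{-1}$, so it remains to bound the integral. We split it at
\[
t_0=\frac{c_1}{\sqrt N\log N},
\]
where $c_1>0$ is a small constant chosen below.

Let $\phi_N(\xi)=\E\,e(\xi\cdot S_N)$ and $\psi_N(\xi)=\int e(\xi\cdot y)\,d\Psi_N(y)$. We will use the identity
\begin{equation}\label{linearize}
e^{-2\pi\zeta Q(y)}=\frac1{4\zeta^2\sqrt{\det A}}\int_{\R^4}e^{-\pi Q^*(\xi)/(2\zeta)}\,e(\xi\cdot y)\,d\xi\qquad(\re\zeta>0).
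\end{equation}

\begin{claim}\label{claimsmall}
If $|t|\le t_0$, then $|\widehat\mu(z_t)-\widehat\nu(z_t)|\lesssim N^{-3}|z_t|^{-2}$.
\end{claim}
\begin{subproof}
Let $\eta=\re\big(1/(Nz_t)\big)$. By \eqref{linearize} with $\zeta=Nz_t$,
\begin{equation}\label{difference}
|\widehat\mu(z_t)-\widehat\nu(z_t)|\lesssim|Nz_t|^{-2}\int_{\R^4}e^{-c\eta|\xi|^2}|\phi_N(\xi)-\psi_N(\xi)|\,d\xi.
\end{equation}
If $c_0$ is small and $|\xi|\le c_0\sqrt N$, then Taylor's formula gives $\phi_N(\xi)=e^{-2\pi^2|\xi|^2+w}$, where
\[
w=\frac{\E(2\pi i\,\xi\cdot X)^3}{6\sqrt N}+O\Big(\frac{|\xi|^4}N\Big),\qquad|w|\le\pi^2|\xi|^2.
\]
On the other hand, $\psi_N(\xi)=e^{-2\pi^2|\xi|^2}\big(1+\E(2\pi i\,\xi\cdot X)^3/(6\sqrt N)\big)$. Since $|e^w-1-w|\le|w|^2e^{|w|}$, we obtain
\[
|\phi_N(\xi)-\psi_N(\xi)|\lesssim N^{-1}(|\xi|^4+|\xi|^6)e^{-\pi^2|\xi|^2}.
\]
So the ball $|\xi|\le c_0\sqrt N$ contributes $\lesssim N^{-1}$ to the integral in \eqref{difference}.

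Outside this ball we use $|\phi_N-\psi_N|\lesssim1$, which gives a contribution $\lesssim\eta^{-2}e^{-cN\eta}$. For large $N$ we have $|z_t|^2\le2t_0^2$, and hence
\[
N\eta=\frac1{R|z_t|^2}\ge\frac{\log N}{2C_1c_1^2}.
\]
If $c_1$ is small enough, this contribution is also $\lesssim N^{-1}$.
\end{subproof}

By Claim \ref{claimsmall}, the range $|t|\le t_0$ contributes
\[
\lesssim N^{-3}\int_\R|z_t|^{-3}\,dt\lesssim N^{-3}R^2\lesssim N^{-1}\log^2N.
\]

In the range $t_0\le|t|\le1$ we treat $\widehat\mu$ and $\widehat\nu$ separately. Since $\|\psi_N\|_{L^1}\lesssim1$, the identity \eqref{linearize} gives $|\widehat\nu(z_t)|\lesssim(Nt)^{-2}$. This contributes $\lesssim(Nt_0)^{-2}\lesssim N^{-1}\log^2N$.

Finally, \eqref{linearize} with $\zeta=1/R$ expresses $e^{-2\pi Q(y)/R}$ as an average of the characters $e(\xi\cdot y)$ with respect to a probability measure. Therefore
\[
|\widehat\mu(z_t)|\le\sup_\xi\big|\E\,e\big(-tQ(Z_N)+\xi\cdot Z_N\big)\big|.
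\]
We apply Lemma \ref{lemmachar}, and then parts (ii) and (iii) of Proposition \ref{propositionH} with $r=\sqrt N$. This gives
\[
\int_{t_0\le|t|\le1}|\widehat\mu(z_t)|\,\frac{dt}{|z_t|}\lesssim e^{-cN}\log N+\frac1N\Big(\frac1{Nt_0^2}+\log^2N\Big)\lesssim\frac{\log^2N}N.\qedhere
\]
\end{proof}

\section{Estimating the critical moment}\label{sectionmoment}

We return to general $d\ge2$. This section depends only on Section \ref{sectionprelim}.

\begin{theorem}\label{theoremmoment}
Fix $M\ge1$. For every unimodular lattice $\Lambda_0\subset\R^{2d}$ with $\alpha(\Lambda_0)\le M$ and every $r\ge1$,
\[
\int_0^1\alpha(a_ru_t\Lambda_0)^{2/d}\,dt\lesssim1+\log r,
\]
with a constant depending only on $d$ and $M$.
\end{theorem}

We use the method of integral inequalities of Eskin, Margulis, and Mozes \cite{EMM}. Let
\[
\theta=2(d-1)/d<2.
\]
By \eqref{decay}, we can fix $\omega=\omega(d)>1$ such that
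\begin{equation}\label{omega}
\omega^{-\theta}+2d\,c_\theta(\omega)\le1/2.
\end{equation}
For a nonnegative function $F$ on the orbit $G\Lambda_0$, let
\[
\Av F(\Lambda):=\int_KF(a_\omega\kappa\Lambda)\,d\kappa.
\]
Throughout the section, constants depend only on $d$ and $M$.

\subsection{Subgroups of rank other than $d$}
The function constructed in the next proposition is that of Benoist and Quint \cite{BQ}. For us it is essential to keep track of the exponents.

\begin{proposition}\label{propositionf}
There exists a $K$-invariant function $f:G\Lambda_0\to[1,\infty)$ such that:
\begin{itemize}
\item[(i)] $f(\Lambda_0)=1$ and $f(g\Lambda)\le\|g\|f(\Lambda)$;
\item[(ii)] $\alpha_k\lesssim f^{k^*}$ for all $0\le k\le2d$;
\item[(iii)] $\Av(f^\theta)\le\frac12f^\theta+\omega^6$.
\end{itemize}
\end{proposition}
\begin{proof}
Let $\delta_k=k(2d-k)$, and let $C_0$ be as in Lemma \ref{lemmamother}. Fix $0<\epsilon<1$, depending only on $d$ and $M$, such that
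\begin{equation}\label{epsilon}
(2\omega^2)^dC_0\epsilon<1,\qquad\text{and}\qquad\|v_\Delta\|_1>\epsilon\ \text{ for all primitive }\Delta\subset\Lambda_0.
\end{equation}
For $0<k<2d$ and $v\in\bigwedge^k\R^{2d}$ let
\[
\varphi(v)=\sup\{\rho>0:\|v\|_\rho\le\epsilon^{\delta_k}\},
\]
where the supremum of the empty set is $0$. Let
\[
f(\Lambda)=\max\Big(1,\ \sup_\Delta\varphi(v_\Delta)\Big),
\]
where $\Delta$ runs over the primitive subgroups of $\Lambda$ of rank $0<k<2d$.

By \eqref{scales} we have $\varphi(gv)\le\|g\|\varphi(v)$, and by \eqref{epsilon} we have $f(\Lambda_0)=1$. This proves (i), and shows that $f$ is finite on $G\Lambda_0$. If $\Delta\subset\Lambda$ has rank $0<k<2d$, then $2f(\Lambda)>\varphi(v_\Delta)$, and so
\[
\epsilon^{\delta_k}<\|v_\Delta\|_{2f(\Lambda)}\le(2f(\Lambda))^{k^*}\|v_\Delta\|_1.
\]
This proves (ii), the cases $k=0,2d$ being trivial. For (iii) we need two claims.

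\begin{claim}\label{claimcontract}
If $0<\varphi(v)<\infty$, then $\int_K\varphi(a_\omega\kappa v)^\theta\,d\kappa\le c_\theta(\omega)\varphi(v)^\theta$.
\end{claim}
\begin{subproof}
There is a component $v_j$ with $m_j\ge1$ and $\varphi(v)^{m_j}[v_j]=\epsilon^{\delta_k}$, since otherwise the defining inequality would hold for some $\rho>\varphi(v)$. For every $g\in G$ we then have
\[
\varphi(gv)\le\big(\epsilon^{\delta_k}/[gv_j]\big)^{1/m_j}=\varphi(v)\big([gv_j]/[v_j]\big)^{-1/m_j}.
\]
Now apply Lemma \ref{lemmamean}.
\end{subproof}

Fix $\Lambda\in G\Lambda_0$. If $f(\Lambda)<\omega^2$, then $f(a_\omega\kappa\Lambda)\le\omega^3$ for all $\kappa$, and (iii) holds at $\Lambda$. So suppose that $\rho:=f(\Lambda)/\omega^2\ge1$. Let $\mathcal D$ be the set of primitive $\Delta\subset\Lambda$ of rank $0<k<2d$ such that $\varphi(v_\Delta)\ge\rho$.

\begin{claim}\label{claimunique}
The set $\mathcal D$ contains at most one subgroup of each rank.
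\end{claim}
\begin{subproof}
Suppose that $\Delta\ne\Delta'$ are elements of $\mathcal D$ of rank $k$. Let $k-j$ and $k+j$ be the ranks of $\Delta\cap\Delta'$ and $\Delta\vee\Delta'$. We have $2\delta_k=\delta_{k-j}+\delta_{k+j}+2j^2$ with $j\ge1$, so Lemma \ref{lemmamother} gives
\[
\|v_{\Delta\cap\Delta'}\|_\rho\,\|v_{\Delta\vee\Delta'}\|_\rho\le C_0^2\epsilon^{2\delta_k}\le\big(C_0\epsilon^{1+\delta_{k-j}}\big)\big(C_0\epsilon^{1+\delta_{k+j}}\big).
\]
Thus one of these two groups, say $\Gamma$ of rank $l$, satisfies $\|v_\Gamma\|_\rho\le C_0\epsilon^{1+\delta_l}$. By \eqref{scales} and \eqref{epsilon},
\[
\|v_\Gamma\|_{2f(\Lambda)}\le(2\omega^2)^d\|v_\Gamma\|_\rho<\epsilon^{\delta_l}.
\]
If $l=0$ or $l=2d$, this says that $1<1$. Otherwise it says that $\varphi(v_\Gamma)\ge2f(\Lambda)$. Both are impossible.
\end{subproof}

If $\Delta\notin\mathcal D$, then $\varphi(a_\omega\kappa v_\Delta)\le\omega\rho=f(\Lambda)/\omega$. Hence
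\[
f(a_\omega\kappa\Lambda)^\theta\le1+\omega^{-\theta}f(\Lambda)^\theta+\sum_{\Delta\in\mathcal D}\varphi(a_\omega\kappa v_\Delta)^\theta.
\]
Integrating over $\kappa$, and using the two claims together with \eqref{omega}, we obtain (iii).
\end{proof}

\subsection{Subgroups of rank $d$}
Let
\[
F(\Lambda):=\max\big\{\|v_\Delta\|_1^{-2/d}:\Delta\subset\Lambda\text{ primitive of rank }d\big\}.
\]
The function $F$ is $K$-invariant, and by \eqref{scales} we have $F\asymp\alpha_d^{2/d}$ and $F(g\Lambda)\le\|g\|^2F(\Lambda)$. The point of the following inequality is that the coefficient of $F$ is exactly $1$.

\begin{proposition}\label{propositionF}
There exists $C_2\ge1$ such that $\Av F\le F+C_2f^\theta$ on $G\Lambda_0$.
\end{proposition}
\begin{proof}
Fix $\Lambda$, let $\Delta$ attain the maximum, and write $v=v_\Delta$. We distinguish two cases.
\begin{itemize}
\item[Case 1:] Every other primitive subgroup $\Delta'$ of rank $d$ satisfies $\|v_{\Delta'}\|_1>\omega^{2d}\|v\|_1$. The element $a_\omega\kappa$ changes $\|\cdot\|_1$ by a factor of at most $\omega^d$, so $F(a_\omega\kappa\Lambda)=\|a_\omega\kappa v\|_1^{-2/d}$ for all $\kappa$. Choose $j$ with $[v_j]=\|v\|_1$. Then
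\[
\Av F(\Lambda)\le\int_K[a_\omega\kappa v_j]^{-2/d}\,d\kappa\le[v_j]^{-2/d}=F(\Lambda).
\]
The second inequality is trivial if $m_j=0$. Otherwise it is Lemma \ref{lemmamean}, with $2m_j/d\le2$ in the role of $\theta$.

\item[Case 2:] Some primitive $\Delta'\ne\Delta$ of rank $d$ satisfies $\|v_{\Delta'}\|_1\le\omega^{2d}\|v\|_1$. By \eqref{submodular} and Proposition \ref{propositionf}(ii), there exists $j\ge1$ such that
\[
\|v\|_1^{-2}\lesssim\alpha_{d-j}(\Lambda)\,\alpha_{d+j}(\Lambda)\lesssim f(\Lambda)^{2(d-1)}.
\]
Hence $\Av F(\Lambda)\le\omega^2F(\Lambda)\lesssim f(\Lambda)^\theta$.\qedhere
\end{itemize}
\end{proof}

\subsection{Completion of the proof}
\begin{proof}[Proof of Theorem \ref{theoremmoment}]
Let $\Phi=F+2C_2f^\theta$ and $b=2C_2\omega^6$. By Propositions \ref{propositionf} and \ref{propositionF},
\begin{equation}\label{Phi}
\Av\Phi\le\Phi+b,\qquad\Phi(g\Lambda)\le\|g\|^2\Phi(\Lambda),\qquad\Phi(\Lambda_0)\lesssim1.
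\end{equation}
For $k\ne d$ we have $\alpha_k^{2/d}\lesssim f^{2k^*/d}\le f^\theta$, and therefore $\alpha^{2/d}\lesssim\Phi$. Let
\[
h(g)=\int_K\Phi(g\kappa\Lambda_0)\,d\kappa.
\]
This function is bi-$K$-invariant, so $h(g)=h(a_{\|g\|})$. By \eqref{Phi}, it satisfies
\begin{equation}\label{super}
\int_Kh(a_\omega\kappa g)\,d\kappa\le h(g)+b.
\end{equation}

\begin{claim}\label{claimh}
For all $r\ge1$, we have $h(a_r)\lesssim1+\log r$.
\end{claim}
\begin{subproof}
Let $\kappa_1,\kappa_2,\ldots$ be independent and uniformly distributed in $K$. Let $g_0$ be the identity, let $g_n=a_\omega\kappa_ng_{n-1}$, and let $\tau$ be the first $n\ge0$ for which $\|g_n\|\ge r$. Then $\|g_{\min(n,\tau)}\|\le\omega r$ for all $n$.

Fix a unit vector $x\in\R^2$. The increments of $\log|g_nx|$ are bounded, independent, and identically distributed, with mean $\chi=\int_K\log|a_\omega\kappa x|\,d\kappa$. We have $\log s>(1-s^{-2})/2$ for $s\ne1$, and $c_2(\omega)=1$, so $\chi>0$. Optional stopping gives
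\[
\chi\,\E\min(n,\tau)=\E\log|g_{\min(n,\tau)}x|\le\log(\omega r).
\]
Thus $\tau$ is almost surely finite, and $\E\tau\lesssim1+\log r$.

By \eqref{super}, the sequence $h(g_n)-bn$ is a supermartingale. Optional stopping and Fatou's lemma give
\[
\E\,h(g_\tau)\le\Phi(\Lambda_0)+b\,\E\tau\lesssim1+\log r.
\]
Finally, $r\le\|g_\tau\|\le\omega r$, so $h(a_r)\le\omega^2h(g_\tau)$ by \eqref{Phi}.
\end{subproof}

It remains to pass from circles to horocycles. For $0\le t\le1$, let $\kappa_t\in K$ be the rotation whose first row is a positive multiple of $(1,t)$. Then $u_t=l_t\kappa_t$, where $l_t$ is lower triangular and bounded. Since $r\ge1$, the matrix $a_rl_ta_r^{-1}$ is bounded as well. So $\alpha(a_ru_t\Lambda_0)\asymp\alpha(a_r\kappa_t\Lambda_0)$ by \eqref{lipschitz}. The angle of $\kappa_t$ is $\pm\arctan t$, and therefore
\[
\int_0^1\alpha(a_ru_t\Lambda_0)^{2/d}\,dt\lesssim\int_K\alpha(a_r\kappa\Lambda_0)^{2/d}\,d\kappa\lesssim h(a_r).
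\]
Claim \ref{claimh} completes the proof.
\end{proof}

\section{Lower bounds}\label{sectionsharp}

We close with the classical examples which show that no power can be saved in any of the three theorems, and that some unbounded factor must remain.

\begin{proposition}
The following hold.
\begin{itemize}
\item[(i)] For every $d\ge2$ and $r\ge4$, we have $\int_0^1\alpha(a_ru_t\Z^{2d})^{2/d}\,dt\gtrsim\log r$.
\item[(ii)] Let $Q(x)=|x|^2$ on $\R^4$. Then $|E_Q(r,0)|\gtrsim r^2\log\log r$ for arbitrarily large $r$.
\item[(iii)] Let $Q$ be as in \textup{(ii)}, and let $X$ be uniformly distributed on $\{-1,0,1\}^4$. Then $D_N\gtrsim N^{-1}\log\log N$ for all large $N$.
\end{itemize}
\end{proposition}
\begin{proof}
(i) Let $p/q\in[0,1)$ be a reduced fraction with $q\le r/2$, and suppose that $0\le t-p/q\le r^{-2}$. The image under $a_ru_t$ of the subgroup $\{(-pm,qm):m\in\Z^d\}$ has covolume $\lesssim(q/r)^d$. These intervals of $t$ are disjoint subsets of $[0,1]$. So the integral is $\gtrsim\sum_{p/q}q^{-2}\gtrsim\log r$.

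(ii) Given a large integer $N$, choose an odd $n\in[N/2,N]$ which is divisible by all odd primes up to $\frac12\log N$. By Jacobi's four square formula and Mertens' theorem,
\[
\#\{x\in\Z^4:|x|^2=n\}=8\sum_{m\mid n}m\gtrsim N\log\log N.
\]
This number is the jump of $E_Q(r,0)$ at $r=\sqrt n$.

(iii) By the local limit theorem, $\P(Z_N=x)\gtrsim N^{-2}$ for all $x\in\Z^4$ with $|x|^2\le N$. So with $n$ as above, the law of $Q(S_N)$ has an atom of mass $\gtrsim N^{-1}\log\log N$ at $n/N$. The law of $Q(Y)$ has no atoms.
\end{proof}

\end{document}
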